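\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\edim}{\operatorname{edim}}
\newcommand{\chr}{\operatorname{char}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\length}{\operatorname{length}}
\newcommand{\ev}{\mathrm{even}}
\newcommand{\od}{\mathrm{odd}}

\begin{document}

\title[A Uniform Bound on Andr\'e-Quillen Dimension]
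{A Uniform Bound on Finite Andr\'e-Quillen Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quillen conjectured that if the Andr\'e-Quillen homology of a homomorphism of
Noetherian rings vanishes in all large degrees, then it vanishes from degree 3
on. This is now a theorem in positive characteristic. We treat characteristic
zero, and show that the vanishing begins by an explicit degree which depends
only on the embedding dimension. We also show that a sufficiently long gap in
the homology forces vanishing in all higher degrees. As a consequence, finite
Andr\'e-Quillen dimension is detected in a fixed finite range of degrees, and a
uniform version of Quillen's conjecture, with 2 replaced by our bound, holds in
every characteristic.
\end{abstract}

\maketitle

\section*{Introduction}

All rings in this paper are commutative and Noetherian, apart from the graded
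and differential graded algebras which occur in the proofs.

Let $R\to S$ be a surjection of local rings with residue field $\ell$, and
suppose that the Andr\'e-Quillen homology $D_s(S|R;\ell)$ is zero for $s\gg0$.
We ask where the vanishing begins. When $\chr\ell=2$, J. Turner \cite{Tur} showed
that the answer is governed by the nilpotency of Dwyer's homotopy operations on
$\Tor^R_*(S,\ell)$. His method has since been extended to all primes; see
\cite{Sch}. These operations give no information in characteristic zero, and
there, as far as we know, no general bound has been available. Our main theorem
provides one. Set
$$
N(e)=(2e+3)^{(4e+2)^2}.
$$

\bigskip
\noindent{\bf Theorem A:} {\it Let $R\to S$ be a surjective homomorphism of
local rings with residue field $\ell$ of characteristic zero, and let
$\edim R\leq e$. If $D_s(S|R;\ell)=0$ for $s\gg0$, then $D_s(S|R;\ell)=0$ for
all $s>N(e)$.}
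\bigskip

\noindent{\bf Note:} Neither ring is assumed to be graded or Cohen-Macaulay,
and $S$ may have infinite flat dimension over $R$. The bound does not depend on
the number or the orders of the equations which define the two rings.

\subsection*{Connection to conjectures of Quillen}

Quillen made two conjectures in \cite[(5.6), (5.7)]{Qui}. The one which assumes
that $S$ has finite flat dimension over $R$ was proved by L. Avramov
\cite{Avr3} and strengthened by B. Briggs and S. Iyengar \cite{BI}. The other
is the following.

\bigskip
\noindent{\bf Conjecture:} {\it If $R\to S$ is essentially of finite type and
$D_s(S|R;-)=0$ for $s\gg0$, then $D_s(S|R;-)=0$ for $s\geq3$.}
\bigskip

Avramov \cite{Avr3} proved it when $R$ or $S$ is locally a complete
intersection, Avramov and Iyengar \cite{AI} when $S$ is a retract of $R$, and
Turner \cite{Tur} for Cohen-Macaulay rings of characteristic 2. Recently
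T. Sch\"urg \cite{Sch} proved it for all surjections of local rings of positive
residue characteristic; his paper also describes related work of Liu. In
characteristic zero the cited results all restrict the rings or the map.

Theorem A extends to arbitrary local homomorphisms, where it gives a finite
test for the hypothesis of the Conjecture. For a local homomorphism
$\varphi:(R,\fm)\to S$ put
$$
e(\varphi)=\edim R+\edim(S/\fm S).
$$

\bigskip
\noindent{\bf Theorem B:} {\it Let $\varphi:R\to(S,\ell)$ be a local
homomorphism with $\chr\ell=0$ and $e(\varphi)\leq e$.
\begin{enumerate}
\item If $n\geq1$ and $D_s(S|R;\ell)=0$ for $n<s\leq(2e+3)n$, then
$D_s(S|R;\ell)=0$ for all $s>n$.
\item $D_s(S|R;\ell)=0$ for $s\gg0$ if and only if $D_s(S|R;\ell)=0$ for
$N(e)<s\leq(2e+3)N(e)$, and then $D_s(S|R;\ell)=0$ for all $s>N(e)$.
\end{enumerate}}
\bigskip

Together with Sch\"urg's theorem, this gives a statement with no restriction on
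the characteristic and no finite type hypothesis.

\bigskip
\noindent{\bf Theorem C:} {\it Let $\varphi:R\to S$ be a homomorphism of rings
such that, for each $\fn\in\spec S$, the induced local homomorphism satisfies
$e(\varphi_\fn)\leq e$. The following are equivalent:
\begin{enumerate}
\item $D_s(S|R;-)=0$ for $s\gg0$;
\item for each $\fn\in\spec S$, $D_s(S|R;S_\fn/\fn S_\fn)=0$ for $s\gg0$;
\item $D_s(S|R;-)=0$ for $s>N(e)$.
\end{enumerate}}
\bigskip

For example, if $R$ is a quotient of a regular ring of dimension $a$, and $S$
is a localization of an $R$-algebra with $b$ generators, one may take $e=a+b$.

\bigskip
\noindent{\bf Note:} We do not decide the Conjecture itself in characteristic
zero, since our conclusion has $N(e)$ in place of 2. Nor do we claim that
$N(e)$ is close to optimal.

\subsection*{Organization of this paper}

The first section collects facts about minimal models. Most are versions of
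results from rational homotopy theory, carried to local algebra as in
\cite{AH}: Ginsburg's degeneration theorem \cite{Gin}, the mapping theorem of
F\'elix and Halperin \cite{FH}, and the depth theorem \cite{FHJLT}. We prove
the forms that we need. The second section proves Theorem A, by adjoining the
variables of a minimal model of $S$ over $R$ one at a time. We show that the
degrees of consecutive variables have bounded ratio, that few even variables
have large degree, and that the partial models near the top have bounded
homology. An Euler characteristic estimate then bounds the top degree. The
result can be viewed as a relative counterpart of the degree bounds of
Friedlander and Halperin \cite{FrH} for elliptic spaces. The last two sections
deduce Theorems B and C.

\section{Minimal models in characteristic zero}

\subsection{Free DG algebras and word length}

In the first two sections $\ell$ is a field of characteristic zero. Our DG
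algebras are non-negatively graded and graded-commutative, with differential
$d$ of degree $-1$. We write $A[Y]$ for an extension of $A$ by free variables,
polynomial in even degrees and exterior in odd degrees, and we identify a set
of variables with its span. See \cite{Avr2} for background.

A {\it free DG algebra} is one of the form $A=\ell[Y]$ with $H_0(A)=\ell$,
where $Y$ lies in positive degrees and is finite in each degree. Put
$\fm_A=(Y)$ and $QA=\fm_A/\fm_A^2$. We call $A$ {\it minimal} if
$dY\subseteq\fm_A^2$. Every free DG algebra $A$ is the tensor product of a
minimal one $A'$, its {\it minimal model}, and a contractible one. Thus
$QA'\cong H(QA)$, and $\fm_{A'}^j\to\fm_A^j$ is a quasi-isomorphism for all $j$.

We often use the following remark. If a DG $A$-module has homology only in
degrees $0,\ldots,e$, then its truncations filter it with $e+1$ subquotients,
each quasi-isomorphic to a direct sum of shifts of $\ell$.

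\begin{lemma}\label{closure}
Let $A=\ell[Y]$ be minimal. There is an extension $\cK=A[\sigma Y]$, with
$|\sigma y|=|y|+1$, having the following properties.
\begin{enumerate}
\item $d(\sigma y)-y$ lies in $\fm_A\fm_\cK$ and involves only variables $x$
and $\sigma x$ with $|x|<|y|$. In particular
$d(\fm_A^j\cK)\subseteq\fm_A^{j+1}\cK$.
\item $H(\cK)=\ell$, and for $j\geq0$ every cycle in $\fm_A^{j+1}\cK$ is the
boundary of an element of $\fm_A^j\cK$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that 1.\ holds. Then $d=d'+d''$, where $d'$ is the derivation with
$d'(\sigma y)=y$ and $d'y=0$, and $d''$ raises word length. The map $d'$ is
exact in positive word length, and raises the number of factors from $Y$ by
exactly one. The shortest component of a cycle of positive degree is a
$d'$-cycle, hence a $d'$-boundary. Subtracting the corresponding $d$-boundary
and repeating proves 2., because word length is bounded by degree.

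To construct $\cK$, apply this argument inductively to $\ell[Y_{<|y|}]$. It
gives $dy=d\gamma$ with $\gamma\in\fm_A\fm_\cK$, and we set
$d(\sigma y)=y-\gamma$.
\end{proof}

The next lemma is the analogue of Ginsburg's theorem \cite{Gin}.

\begin{lemma}\label{ginsburg}
Let $A$ be a free DG algebra with $H_s(A)=0$ for $s>e$. Then, for $j\geq0$,
every cycle in $\fm_A^{j+e+1}$ is the boundary of an element of $\fm_A^j$.
\end{lemma}

\begin{proof}
We may assume that $A$ is minimal. For a DG module $L$ put
$T_j(L)=H(\fm_A^j\otimes_A^{\mathbf L}L)$. By Lemma \ref{closure}, each map
$T_{j+1}(\ell)\to T_j(\ell)$ is zero. It follows from the long exact sequences,
by induction on $i$, that $T_{j+i}(L)\to T_j(L)$ is zero whenever $L$ has a
filtration with $i$ subquotients, each quasi-isomorphic to a sum of shifts of
$\ell$. Take $L=A$ and $i=e+1$.
\end{proof}

Let $\K=\bar\ell[\beta]$, where $\bar\ell$ is an algebraic closure of $\ell$,
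$|\beta|=2$, and the differential is zero. The following is a truncated form of
the mapping theorem \cite{FH}.

\begin{lemma}\label{mapping}
Let $A=\ell[Y]$ be minimal, with $H_s(A)=0$ for $h<s\leq t$; we allow
$t=\infty$. Then every morphism of DG $\ell$-algebras $\phi:A\to\K$ vanishes in
all positive degrees $\leq t/(h+1)$.
\end{lemma}

\begin{proof}
Let $g$ be the least positive degree in which $\phi$ is non-zero, and choose
$y\in Y_g$ with $\phi(y)\neq0$. Then $\phi$ factors through
$A/(Y_{<g})$. In this quotient $y$ is a cycle, and $[y]^{h+1}\neq0$ since $\K$
is a domain.

The projection $A[\sigma Y_{<g}]\to A/(Y_{<g})$ is a quasi-isomorphism. Let $z$
be a cycle which represents $[y]$ in the source. It is a boundary in $\cK$, so
it lies in $\fm_AA[\sigma Y_{<g}]$. Put $\bar A=A/(A_{>h}+dA_{h+1})$. Then
$z^{h+1}$ maps to zero in $\bar A[\sigma Y_{<g}]$. The kernel of $A\to\bar A$
has no homology in degrees $\leq t$, so
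$A[\sigma Y_{<g}]\to\bar A[\sigma Y_{<g}]$ is injective on homology in these
degrees. Hence $(h+1)g>t$.
\end{proof}

\subsection{The homotopy Lie algebra}

For a free DG algebra $A$, the algebra $\Ext_A(\ell,\ell)$ is the universal
enveloping algebra of a graded Lie algebra $\pi(A)$. This Lie algebra is
contravariant in $A$, and $\pi^{s+1}(A)$ is naturally dual to $H_s(QA)$; see
\cite{Avr1,AH}. We need a module version of the depth theorem of \cite{FHJLT}.
Compare the grade theorem in \cite[\S35]{FHT}.

\begin{lemma}\label{grade}
Let $A$ be a free DG algebra, and let $L$ be a DG $A$-module whose homology is
non-zero, finite dimensional, and concentrated in degrees $0,\ldots,e$. Put
$U=\Ext_A(\ell,\ell)$ and $M=\Ext_A(L,\ell)$. Then $\Ext^j_U(M,U)\neq0$ for some
$j\leq e$.
\end{lemma}

\begin{proof}
Work in the derived category of $\cE=\RHom_A(\ell,\ell)$. The object
$\cM=\RHom_A(L,\ell)$ is non-zero. It has a filtration with $e+1$ subquotients,
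each a finite sum of shifts of $\cE$. Hence there is a non-zero morphism $f$
from $\cM$ to a shift of $\cE$. Moreover, any composite of $e+1$ morphisms which
starts at $\cM$, and whose factors are zero on homology, is itself zero.

Realize a free resolution of $M$ by triangles
$\cF_j\to\cM_j\stackrel{g_j}{\to}\cM_{j+1}\to\Sigma\cF_j$, with $\cM_0=\cM$,
$\cF_j$ free and $H(g_j)=0$. Suppose that $f=f_jg_{j-1}\cdots g_0$ and that
$\Ext^j_U(M,U)=0$. If $j=0$, then $H(f_j)=0$. If $j>0$, then $H(f_j)$ is a
homomorphism from the $j$th syzygy of $M$ to $U$, so it extends to
$H(\Sigma\cF_{j-1})$. We may then arrange that $H(f_j)=0$ by subtracting a
morphism which factors through $\Sigma\cF_{j-1}$, and this does not change $f$.
In either case $f_j$ factors through $g_j$. If the lemma were false, $f$ would
therefore factor through $g_e\cdots g_0=0$.
\end{proof}

\begin{lemma}\label{growth}
Let $\mathfrak g$ be a finite dimensional, positively graded Lie algebra with
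enveloping algebra $U$, and put $p=\dim\mathfrak g^{\ev}$. Let $M$ be a finitely
generated graded $U$-module with $\sum_{s\leq n}\dim M^s=O(n^a)$. Then
$\Ext^j_U(M,U)=0$ for $j<p-a$.
\end{lemma}

\begin{proof}
For the Poincar\'e-Birkhoff-Witt filtration, $\gr U$ is a finite free module
over the central polynomial ring on $\mathfrak g^{\ev}$. Give $M$ a good
filtration by graded subspaces. Then $\gr M$ is a finite module of dimension
$\leq a$ over this polynomial ring. Its annihilator therefore contains a
regular sequence of length at least $p-a$, which is also regular on $\gr U$.
Thus $\Ext^j_{\gr U}(\gr M,\gr U)=0$ for $j<p-a$, and the usual spectral
sequence \cite[Ch.~2]{Bj} gives the result.
\end{proof}

\subsection{Infinitesimal neighborhoods}\label{thick}

Let $A[Y]$ be an extension of a DG $\ell$-algebra $A$ by finitely many variables
of positive degree, and denote its differential by $\partial$. Put
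$$
\widetilde A=A\otimes_\ell\ell[Y,\bar Y],\qquad dy=\bar y,\quad d\bar y=0.
$$
The inclusion $A\to\widetilde A$ is a quasi-isomorphism. There is a surjection
of DG $A$-algebras $\pi:\widetilde A\to A[Y]$, with $\pi(y)=y$ and
$\pi(\bar y)=\partial y$. As a graded algebra, $\widetilde A$ is free over
$A[Y]$ on the elements $y'=\bar y-\partial y$, of degree $|y|-1$, and these
generate the kernel $J$ of $\pi$.

Consequently $J^i/J^{i+1}$ is a DG $A[Y]$-module with a basis consisting of the
monomials of word length $i$ in the $y'$. Ordering this basis by degree gives a
finite filtration of $J^i/J^{i+1}$, with one subquotient $\Sigma^aA[Y]$ for each
such monomial of degree $a$.

\section{Proof of Theorem A}

\subsection{The minimal model and its gaps}

Let $R\to S$ be a surjection of local rings with residue field $\ell$, and let
$\edim R\leq e$. We may assume that $e\geq1$. By flat base change we may also
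assume that $R$ is complete, so that it is a quotient of a power series ring
$P$ over $\ell$ in at most $e$ variables.

Choose a minimal model $P[V]\to R$, and then a minimal model $P[V,W]\to S$ of
the composite $P[V]\to S$; see \cite[\S7.2]{Avr2}. Both maps are
quasi-isomorphisms, and $\ell[V]$ and $\ell[W]=\ell\otimes_{P[V]}P[V,W]$ are
minimal. Because $\chr\ell=0$, Quillen's theorem \cite[9.5]{Qui} gives
$$
D_s(S|R;\ell)\cong W_s.
$$
Put
$$
B=\ell\otimes_PP[V]=\ell[V],\qquad C=\ell\otimes_PP[V,W]=\ell[V,W].
$$
These are free DG algebras. Their homologies are $\Tor^P(R,\ell)$ and
$\Tor^P(S,\ell)$, so are finite dimensional and vanish above degree $e$. The
algebra $C$ need not be minimal: the differential of $QC$ is given by a linear
map $d_0:W\to V$.

Our first result does not require $W$ to be finite. Its proof lifts a class to
an infinitesimal neighborhood, a device also used in \cite{Sch}, and then
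applies Lemma \ref{ginsburg} to both $B$ and $C$.

\begin{theorem}\label{gap}
If $n\geq1$ and $W_s=0$ for $n<s\leq(2e+3)n$, then $W_s=0$ for all $s>n$.
\end{theorem}

\begin{proof}
Otherwise let $w$ be a variable of least degree $m>n$, so that $m>(2e+3)n$. Put
$Z=B[W_{\leq n}]$. Then $dw$ is a cycle in $Z$. Since $Z$ and $C$ agree in
degrees below $m$, we have $H_s(Z)=0$ for $e<s\leq m-2$.

Apply \S\ref{thick} to $B\subseteq Z$, obtaining $\pi:\widetilde B\to Z$ with
kernel $J$. The basis of $J^i/J^{i+1}$ lies in degrees between $0$ and
$i(n-1)$, and $m-2-(2e+3)(n-1)>e$. Hence
$$
H_{m-2}(J^i/J^{i+1})=0\qquad\text{for }1\leq i\leq2e+3.
$$
We can therefore choose, by successive corrections, an element
$u\in\widetilde B$ with $\pi(u)=dw$ and $du\in J^{2e+4}$.

Let $\widetilde\fm$ be the ideal generated by all the variables of
$\widetilde B$. It contains $J$. By the construction of $\widetilde B$, each
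inclusion $\fm_B^j\to\widetilde\fm^j$ is a quasi-isomorphism. So Lemma
\ref{ginsburg} for $B$ gives $du=dv$ with $v\in\widetilde\fm^{e+3}$. The cycle
$u-v$ has degree $m-1>e$, so it is a boundary. Applying $\pi$, we find
$\gamma\in Z$ with
$$
d(w-\gamma)=\pi(v)\in\fm_C^{e+3}.
$$
Now Lemma \ref{ginsburg} for $C$ gives $\pi(v)=dv'$ with $v'\in\fm_C^2$. The
cycle $w-\gamma-v'$ has degree $m>e$, so it is a boundary in $C$. But the
projection $\fm_C\to Q\ell[W]=W$ kills $\gamma$, $v'$ and all boundaries, and it
does not kill $w$. This is a contradiction.
\end{proof}

\subsection{Counting even variables}

For the rest of this section we assume that $W$ is finite and non-empty.

\begin{proposition}\label{count}
The rank $\kappa$ of $d_0:W_{\ev}\to V_{\od}$ is at most $2e$.
\end{proposition}

\begin{proof}
Let $\nu$ be the dimension of the kernel of $d_0:W_{\od}\to V_{\ev}$. We show
that $\nu\leq e$ and that $\kappa-\nu\leq e$.

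The kernel $\mathfrak k$ of $\pi(C)\to\pi(B)$ is dual to the cokernel of
$V\to H(QC)$, which is the kernel of $d_0$ on $W$. So $\mathfrak k$ is a finite
dimensional ideal with $\dim\mathfrak k^{\ev}=\nu$. The algebra
$U=\Ext_C(\ell,\ell)$ is a free module over the Noetherian algebra
$U\mathfrak k$. By Lemma \ref{growth}, $\Ext^j_{U\mathfrak k}(\ell,U)=0$ for
$j<\nu$. By the Hochschild-Serre spectral sequence, $\Ext^j_U(\ell,U)=0$ for
$j<\nu$. Lemma \ref{grade}, with $A=L=C$, now gives $\nu\leq e$. (This is the
argument of \cite{FHJLT} for the radical.)

For the second inequality, choose $n$ larger than all the degrees in $W$.
Consider the DG subalgebras
$$
B'=\ell[V_{\leq n}]\subseteq B,\qquad C'=\ell[V_{\leq n},W]\subseteq C.
$$
Let $p$ be the number of odd variables of $B'$. The minimal model of $C'$ has
$p'=p-\kappa+\nu$ odd variables. The two inclusions have the same fiber:
$$
T=\ell\otimes_{B'}B=\ell[V_{>n}]=\ell\otimes_{C'}C.
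$$
By Lemma \ref{closure}, $\Tor^{C'}(\ell,\ell)$ is a free graded-commutative
algebra on finitely many generators, exactly $p'$ of which are even. Since
$H(C)$ is finite dimensional, it follows that
$$
\sum_{s\leq i}\dim H_s(T)=O(i^{p'}).
$$
On the other hand, the dual of $H(T)$ is $M=\Ext_{B'}(B,\ell)$. The algebra
$\Ext_{B'}(\ell,\ell)$ is the enveloping algebra of a finite dimensional Lie
algebra whose even part has dimension $p$. It is Noetherian, so $M$ is finitely
generated over it, because $H(B)$ is finite dimensional. Lemmas \ref{grade} and
\ref{growth} give $p-p'\leq e$, as required.
\end{proof}

\subsection{Boundedness of the partial models}

List the variables of $W$ as $w_1,\ldots,w_r$ in order of non-decreasing degree,
and put
$$
X_j=P[V,w_1,\ldots,w_j],\qquad Z_j=\ell\otimes_PX_j.
$$
Call a complex {\it bounded} if its homology vanishes in large degrees. Thus
$X_r\simeq S$ is bounded. The complex $Z_j$ is quasi-isomorphic to the Koszul
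complex of $X_j$ on the variables of $P$, and each $H_s(X_j)$ is a finite
$P$-module. By Nakayama's lemma, $X_j$ is bounded if and only if $Z_j$ is.

Write $h_j$ for the top degree of $H(X_j)$. If $|w_j|$ is even, there is an
exact sequence
$$
0\longrightarrow X_{j-1}\longrightarrow X_j
\xrightarrow{\ \partial/\partial w_j\ }\Sigma^{|w_j|}X_j\longrightarrow0.
$$
If $|w_j|$ is odd, $X_j$ is the mapping cone of multiplication by $dw_j$ on
$X_{j-1}$. Hence
\begin{equation}\label{width}
\begin{aligned}
h_{j-1}&\leq h_j+|w_j|-1&&\text{if $|w_j|$ is even,}\\
h_{j-1}&=h_j-|w_j|&&\text{if $|w_j|\geq3$ is odd and $X_{j-1}$ is bounded.}
\end{aligned}
\end{equation}

\begin{lemma}\label{inject}
Suppose that $X_j$ is bounded, and that $g$ is even with $2g\geq|w_j|$. Then
$d_0$ is injective on the span of those variables among $w_1,\ldots,w_j$ which
have degree $g$.
\end{lemma}

\begin{proof}
Let $z\neq0$ be an element of this span with $d_0z=0$. Choose a map of graded
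algebras $\phi:Z_j\to\K$ which has $\phi(z)=\beta^{g/2}$, and which kills $V$
and all the $w_l$ of degree different from $g$. For $l\leq j$, the image of
$dw_l$ in $\ell[W]$ is decomposable and has degree less than $2g$. So
$\phi(dw_l)=0$, and $\phi$ is a morphism of DG algebras.

The minimal model of $Z_j$ has a generator which is congruent to $z$ modulo $V$
and decomposables. It is mapped by $\phi$ to $\beta^{g/2}$. Since $Z_j$ is
bounded, this contradicts Lemma \ref{mapping} with $t=\infty$.
\end{proof}

The next proposition is the main step. Put $t_0=4e(e+1)+2$.

\begin{proposition}\label{bounded}
If $X_j$ is bounded and $|w_j|\geq t_0$, then $X_{j-1}$ is bounded.
\end{proposition}

\begin{proof}
Put $m=|w_j|$, $X=X_{j-1}$, $Z=Z_{j-1}$ and $\epsilon=dw_j$. By (\ref{width}) we
may assume that $m$ is odd. Since $X$ contains all the variables of degree less
than $m$,
\begin{equation}\label{range}
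H_s(X)=0\ \text{ for }1\leq s\leq m-2,\qquad
H_s(Z)=0\ \text{ for }e<s\leq m-2.
\end{equation}
Suppose that $X$, and hence $Z$, is unbounded. As $Z_j$ is bounded,
multiplication by $\epsilon$ is bijective on $H(Z)$ in large degrees. So the
class of $\epsilon$ in $H(Z)$ is not nilpotent. We derive a contradiction in
four steps.

\medskip
\noindent{\it Step 1: There is a morphism $\phi:Z\to\K$ with $\phi(V)=0$ and
$\phi(\epsilon)\neq0$.} We adapt Halperin's argument with pure algebras
\cite{Hal}. Put $\bar B=B/(B_{>e}+dB_{e+1})$. Then $Z\to\bar Z=\bar B\otimes_BZ$
is a quasi-isomorphism. The ideal $\mathfrak b\subseteq\bar Z$ generated by $V$
and the odd variables $w_l$ is nilpotent, and $\bar Z/\mathfrak b$ is the
polynomial ring on the even variables $w_l$. Let $\mathfrak a$ be the ideal of
this polynomial ring generated by the residues of the $dw_l$, for $l<j$ and
$|w_l|$ odd.

If the residue of a power $\epsilon^u$ were in $\mathfrak a$, then for suitable
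polynomials $f_l$ the cycle $\epsilon^u-d(\sum f_lw_l)$ would lie in
$\mathfrak b$. The class of $\epsilon$ would then be nilpotent. So the
Nullstellensatz provides a zero $(c_l)$ of $\mathfrak a$, over $\bar\ell$, at
which $\epsilon$ does not vanish. Define $\phi(w_l)=c_l\beta^{|w_l|/2}$ for
$|w_l|$ even, and let $\phi$ kill all other variables.

\medskip
\noindent{\it Step 2: There is an $i$ with $W_i=0$ and $m-1-4e\leq i\leq m-1$.}
The $2e+1$ even integers in this interval are all at least $m/2$, since
$m\geq t_0\geq8e+2$. By Lemma \ref{inject}, $d_0$ is injective on $W_i$ for each
of them. By Proposition \ref{count}, at most $2e$ of these $W_i$ are non-zero.

\medskip
\noindent{\it Step 3: The module of differentials splits at degree $i$.} Let
$\delta:X\to\Omega$ be the universal $P[V]$-linear derivation. The DG $X$-module
$\Omega$ has basis $\delta w_1,\ldots,\delta w_{j-1}$, with
$|\delta w_l|=|w_l|$. Let $\Omega'$ be the DG submodule spanned by the basis
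elements of degree less than $i$, and put $\Omega''=\Omega/\Omega'$. The basis
of $\Omega'$ lies in degrees $a'$ with $1\leq a'\leq i-1$, and that of
$\Omega''$ in degrees $a''$ with $i+1\leq a''\leq m$.

Both $a''-1-a'$ and $m-1-a'$ lie between $1$ and $m-2$. Filtering by the bases
and using (\ref{range}), we get
$$
H_{-1}\Hom_X(\Omega'',\Omega')=0,\qquad H_{m-1}(\Omega')=0.
$$
The first equality shows that $\Omega\to\Omega''$ has a section $\iota$ which is
a morphism of DG modules. Let $\alpha\in\Omega''$ be the image of the cycle
$\delta\epsilon$. The second equality shows that $\delta\epsilon$ is homologous
to $\iota(\alpha)$. Since $\epsilon$ is decomposable in $\ell[W]$, the image of
$\alpha$ in $\ell\otimes_X\Omega''$ is zero.

\medskip
\noindent{\it Step 4: The Euler derivation.} View $\K$ as a DG $X$-algebra
through $\phi$. The rule $f\mapsto|f|\,\phi(f)$ is a derivation $X\to\K$ which
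vanishes on $P[V]$ and on boundaries. It therefore defines a morphism of DG
modules $\eta:\Omega\to\K$, and
$$
\eta\iota(\alpha)=\eta(\delta\epsilon)=(m-1)\,\phi(\epsilon)\neq0.
$$
The morphism $\eta\iota$ factors through the DG $Z$-module
$L=\ell\otimes_P\Omega''$.

Let $A\to Z$ be the minimal model, and let $L'\to L$ be a minimal semi-free
resolution of $L$ over $A$. The basis of $L'$ lies in degrees $\geq i+1$. Choose
a cycle $\alpha'\in L'$ which represents the class of $\alpha$. The map
$\ell\otimes_AL'\to\ell\otimes_ZL$ is a quasi-isomorphism, and its source has
zero differential. By Step 3, $\alpha'$ therefore lies in $\fm_AL'$. So the
coefficients of $\alpha'$ have positive degrees not exceeding
$(m-1)-(i+1)<4e$.

By (\ref{range}) and Lemma \ref{mapping}, $\phi$ vanishes on $A$ in all positive
degrees up to $(m-2)/(e+1)\geq4e$. Hence the $A$-linear composite
$L'\to L\to\K$ kills $\alpha'$. This contradicts $\eta\iota(\alpha)\neq0$.
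\end{proof}

\subsection{Completion of the proof}

Put $\lambda=2e+3$, and let $m=|w_r|$ be the top degree of $W$. Suppose, for a
contradiction, that $m>N(e)=\lambda^{(4e+2)^2}$.

\medskip
\noindent{\it The last variables.} By Proposition \ref{bounded} and descending
induction, $X_j$ and $X_{j-1}$ are bounded whenever $|w_j|\geq t_0$. Applying
Lemma \ref{inject} with $w_j$ the last variable of degree $g$, we see that $d_0$
is injective on $W_g$ for every even $g\geq t_0$. By Proposition \ref{count},
there are at most $2e$ even variables of degree $\geq t_0$. Also $w_r$ is even,
since otherwise (\ref{width}) would give $h_{r-1}<0$.

We have $|w_1|=1$, and $|w_{l+1}|\leq\lambda|w_l|$ by Theorem \ref{gap}. Hence
$r>4e+1$, and each of the last $4e+1$ variables has degree at least
$m/\lambda^{4e}$, which exceeds $t_0$. The majority of these variables are odd.
Let $n\geq1$ be least such that the last $n$ variables include more odd ones
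than even ones. They consist of $p$ even and $p+1$ odd variables, where
$$
p\geq1,\qquad n=2p+1\leq4e+1.
$$

Apply \S\ref{thick} to the extension $X=X_{r-n}\subseteq X_r$. The elements $y'$
have even degrees $a_1,\ldots,a_{p+1}$ and odd degrees $b_1,\ldots,b_p$. With
$\rho=\lambda^{4e+1}$, all these degrees lie between $m/\rho$ and $m$. By
(\ref{width}), $H(X)$ vanishes above degree $\sum b_l$.

\medskip
\noindent{\it The Euler characteristic.} Let $\fp$ be a prime of $P$ which is
minimal in the support of $S$. The powers of $J$ filter $\widetilde X\simeq X$,
and $J^i$ is zero in degrees below $i$. So, in any finite range of degrees,
$X_\fp$ is an iterated extension of complexes $\Sigma^aS_\fp$, one for each
monomial of degree $a$ in the $y'$. These monomials are counted by the series
$$
G(x)=\sum_aG_ax^a=\frac{\prod_l(1+x^{b_l})}{\prod_l(1-x^{a_l})}.
$$
Put
$$
F(x)=\sum_s\frac{\length H_s(X_\fp)}{\length S_\fp}\,x^s,
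$$
a polynomial of degree at most $\sum b_l$. Additivity of length in the long
exact sequences gives
$$
G(x)=F(x)+(1+x)E(x),
$$
where $E(x)=\sum E_ax^a$ has non-negative coefficients. In particular
$E_a\leq G_a$. Replace $x$ by $-x$ and clear denominators. With
$\Theta(x)=E(-x)\prod_l(1-x^{a_l})$, we obtain
\begin{equation}\label{euler}
\prod_{l=1}^{p}(1-x^{b_l})-F(-x)\prod_{l=1}^{p+1}(1-x^{a_l})=(1-x)\,\Theta(x).
\end{equation}
The left side is a polynomial of degree at most $nm$ which vanishes at $x=1$.
So $\Theta$ is a polynomial of degree less than $nm$.

Let $\|\Theta\|$ be the sum of the absolute values of its coefficients. In a
monomial of degree at most $nm$, each even $y'$ has exponent at most $n\rho$.
Therefore
$$
\|\Theta\|\leq2^{p+1}\sum_{a\leq nm}G_a\leq2^n(n\rho+1)^{p+1}.
$$
Now expand (\ref{euler}) in powers of $1-x$. The second term on the left
vanishes to order at least $p+1$, so the coefficient of $(1-x)^p$ is
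$\prod b_l$. Comparing with the right side gives
$$
\Bigl(\frac m\rho\Bigr)^{p}\leq\prod_lb_l
=\frac{|\Theta^{(p-1)}(1)|}{(p-1)!}
\leq\|\Theta\|\,(nm)^{p-1}.
$$
Hence
$$
m\leq2^n(n\rho+1)^{p+1}\rho\,(n\rho)^{p-1}\leq\bigl(2(n\rho+1)\bigr)^n.
$$
Finally, $2(n\rho+1)\leq(8e+4)\rho\leq\lambda^{4e+3}$. So
$m\leq\lambda^{(4e+3)(4e+1)}<N(e)$, a contradiction. This proves Theorem A.
\hfill$\Box$

\section{Proof of Theorem B}

The reduction to the surjective case is standard, and is valid in every
characteristic.

\begin{lemma}\label{cohen}
Let $\varphi:(R,\fm)\to(S,\ell)$ be a local homomorphism. There is a surjection
of complete local rings $R'\to\widehat S$ with $\edim R'=e(\varphi)$ and
$$
D_s(S|R;\ell)\cong D_s(\widehat S|R';\ell)\qquad\text{for }s\geq2.
$$
\end{lemma}

\begin{proof}
By \cite[(1.1), (1.5)]{AFH}, the map $R\to\widehat S$ factors as
$R\to R'\to\widehat S$, where $R'$ is complete and flat over $R$, the fiber
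$R'/\fm R'$ is regular of dimension $\edim(S/\fm S)$, and the second map is
surjective. Then $\edim R'=e(\varphi)$. The isomorphisms are
\cite[(1.7)]{Avr3}.
\end{proof}

\noindent{\it Proof of Theorem B:} By Lemma \ref{cohen} we may assume that
$\varphi$ is a surjection of complete rings and that $\edim R\leq e$. The case
$e=0$ is trivial. Part 1.\ is then Theorem \ref{gap}. Part 2.\ follows from
Theorem A and from part 1.\ with $n=N(e)$. \hfill$\Box$

\section{Proof of Theorem C}

For residue fields of positive characteristic we use the following result.

\begin{theorem}[Sch\"urg {\cite[Main Theorem]{Sch}}]\label{charp}
Let $R\to S$ be a surjection of local rings whose residue field has positive
characteristic. If its cotangent complex has finite flat dimension over $S$,
then this flat dimension is at most $2$.
\end{theorem}

\noindent{\it Proof of Theorem C:} It is clear that 3.\ implies 1.\ and that
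1.\ implies 2. Assume 2., let $\fn\in\spec S$, and put
$\ell=S_\fn/\fn S_\fn$. Since Andr\'e-Quillen homology localizes,
$D_*(S|R;\ell)$ is the homology of the local homomorphism $\varphi_\fn$.

If $\chr\ell=0$, then $D_s(S|R;\ell)=0$ for $s>N(e)$ by Theorem B. If
$\chr\ell>0$, apply Lemma \ref{cohen} to $\varphi_\fn$. The cotangent complex of
the resulting surjection has finitely generated homology modules, so 2.\ implies
that it has finite flat dimension. Theorem \ref{charp} then gives
$D_s(S|R;\ell)=0$ for $s>2$.

Thus the homology vanishes above degree $N(e)$ with coefficients in every
residue field of $S$. By \cite[S.29]{And}, it vanishes above degree $N(e)$ with
coefficients in every $S$-module. \hfill$\Box$

\end{document}
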